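\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vv}[1]{\boldsymbol{#1}}
\newcommand{\vt}{\vartheta}
\newcommand{\lam}{\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
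\title[Blow-up]{Finite time blow-up for the two-dimensional Boussinesq-Full dispersion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textit{Abstract}.

We construct smooth, exponentially decaying data for which the Boussinesq-Full dispersion systems on $\R^2$ blow up in finite time. The result holds for $b,d>0$ and $a,c\le0$, outside an explicit discrete set of ratios $d/b$, and it includes the Hamiltonian case $b=d$. It also holds for the $(abcd)$ systems for surface waves, in particular for the BBM-BBM and Bona-Smith systems. The singular solution is a curved solitary wave which accelerates as it expands and reaches infinity in finite time.

\tableofcontents

\section{Introduction}

We study a family of models for waves at the interface of two fluid layers lying between a flat bottom and a rigid lid. Let $\gamma\in(0,1)$ be the density ratio and $\epsilon$ the amplitude of the interface relative to the upper depth. Let $\mu$ and $\mu_2$ be the squared ratios of the upper and lower depths to the wavelength. For $\mu\sim\epsilon\ll1$ and $\mu_2\sim1$, Bona, Lannes and Saut \cite{BLS} derived the Boussinesq-Full dispersion systems
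\begin{equation}\label{BFD}
\left\{\begin{aligned}
&(1-b\mu\Delta)\p_t\zeta+\tfrac1\gamma\na\cdot\big((1-\epsilon\zeta)\vv v\big)-\tfrac{\sqrt\mu}{\gamma^2}|D|\coth(\sqrt{\mu_2}|D|)\na\cdot\vv v\\
&\qquad+\tfrac\mu\gamma\Big(a-\tfrac1{\gamma^2}\coth^2(\sqrt{\mu_2}|D|)\Big)\Delta\na\cdot\vv v=0,\\
&(1-d\mu\Delta)\p_t\vv v+(1-\gamma)(1+c\mu\Delta)\na\zeta-\tfrac\epsilon{2\gamma}\na|\vv v|^2=\vv0 .
\end{aligned}\right.
\end{equation}
Here $\zeta$ describes the interface and $\vv v$ is a horizontal velocity. We work on $\R^2$, in the weakly dispersive range
\begin{equation}\label{range}
a\le0,\qquad c\le0,\qquad b>0,\qquad d>0 .
\end{equation}

The Cauchy problem for \eqref{BFD} is locally well-posed in Sobolev spaces \cite{CTA}. Saut and Xu \cite{SX} proved existence on the time scale $1/\epsilon$. In the Hamiltonian case $b=d$, $c<0$, they also proved that small solutions are global; the one-dimensional result is in \cite{AS}. They left open whether large solutions are global for some of these systems.

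The same question arises for the $(abcd)$ systems for surface waves \cite{BCS1,BCS2},
\begin{equation}\label{abcd}
\left\{\begin{aligned}
&(1-b\Delta)\p_t\zeta+\na\cdot(\vv v+a\Delta\vv v+\zeta\vv v)=0,\\
&(1-d\Delta)\p_t\vv v+\na\big(\zeta+c\Delta\zeta+\tfrac12|\vv v|^2\big)=\vv0 .
\end{aligned}\right.
\end{equation}
Their two-dimensional local theory is in \cite{DMS}, and a small data global theorem for $b=d$, $a,c<0$ is in \cite{KM}. For large data, Schonbek \cite{Sc} and Amick \cite{Am} proved global existence in one dimension when $a=b=c=0$ and the depth is positive. The computations of Bona and Chen \cite{BC} indicate blow-up for the one-dimensional BBM-BBM system; see also \cite{BuC,KS}. A scenario of singularity formation in one dimension is described in \cite{BG}. We know of no earlier proof of blow-up on $\R^2$ for \eqref{BFD} or \eqref{abcd} under \eqref{range}.

We show that these systems are not globally well-posed in the plane. A few values of $d/b$ have to be left aside.

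\begin{definition}\label{defS}
For $N=0,1,2,\dots$ let $\varrho_N=\frac1{64}\big(2N+1+\sqrt{12N^2+12N+1}\big)^2$, so that $\varrho_1=1$. The set of exceptional ratios is
\[
\Sigma=\{\varrho_N:\ N\ne1\}=\{\tfrac1{16},\ 2.86\dots,\ 5.66\dots,\ \dots\}.
\]
\end{definition}

The first theorem concerns internal waves.

\begin{theorem}\label{T1}
Let $\gamma\in(0,1)$ and $\epsilon,\mu,\mu_2>0$. Assume \eqref{range} and $d/b\notin\Sigma$, and let $m\ge2$ be an integer. For every sufficiently small $T>0$ there are data $(\zeta_0,\vv v_0)\in C^\infty(\R^2)$, with $\vv v_0$ irrotational, which decay exponentially together with all their derivatives and have the following property. The corresponding solution of \eqref{BFD} belongs to $C([0,T);H^s(\R^2))$ for all $s$, and as $t\to T$,
\begin{equation}\label{rate}
\|\vv v(t)\|_{L^\infty}\sim(T-t)^{-1-\frac1m},\qquad \|\vv v(t)\|_{L^2}\gtrsim(T-t)^{-1-\frac1m}.
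\end{equation}
The solution is bounded on $[0,T)\times\Omega$ for every bounded set $\Omega$.
\end{theorem}

The second one is its counterpart for surface waves.

\begin{theorem}\label{T2}
If \eqref{range} holds and $d/b\notin\Sigma$, the conclusions of Theorem \ref{T1} hold for \eqref{abcd}.
\end{theorem}

\begin{corollary}
Every system \eqref{BFD} or \eqref{abcd} with $b=d>0$ and $a,c\le0$ has smooth solutions on $\R^2$ which blow up in finite time. This covers the BBM-BBM and Bona-Smith systems. In particular, the smallness assumptions in the global theorems of \cite{SX} and \cite{KM} cannot be removed.
\end{corollary}

\begin{remark}
We do not claim that the data satisfy the non-cavitation condition. Under \eqref{range}, the local theory does not require it.
\end{remark}

Let us describe the mechanism. At large amplitude the velocity potential nearly solves $(1-d\Delta)\p_t\phi+\frac12|\na\phi|^2=0$ after rescaling. This equation has plane solitary waves whose amplitude is proportional to their speed $S$. If the front is slightly curved, with unit normal $\vv n$, we find the law
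\begin{equation}\label{law}
6\,\vv n\cdot\na\log S=\na\cdot\vv n .
\end{equation}
Thus an expanding front accelerates. Equation \eqref{law} says that the arrival time of the front is $p$-harmonic with $p=7$. A circular front only gains $S\sim|x|^{1/6}$. However, in a sector there are $7$-harmonic functions which have a finite limit at infinity, and their level sets escape in finite time.

We do not prove that this motion is stable. Instead we steer the front by exponentially small waves, placed ahead of it in the initial data. We show that such waves control the linearized flow at all but finitely many complex frequencies. An exponential weight avoids these frequencies. The price is that the approximate solution must be exponentially accurate.

Several tools are borrowed. Ray laws for nonlinear fronts go back to Whitham \cite{W} and, for solitons, to Ostrovsky and Shrira \cite{OS}. The separable $p$-harmonic functions are those of Krol' \cite{Kr} and Aronsson \cite{Ar}. Our norms on formal series are modeled on those of Boutet de Monvel and Kr\'ee \cite{BK}. Exponential weights around solitary waves come from Pego and Weinstein \cite{PW}, and Lemma \ref{onto} is a controllability test of Hautus type \cite{Ha}.

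\section{Preliminary}

\subsection{Notations}
We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if $f\lesssim g\lesssim f$. Constants may depend on the parameters of the system and on $m$, but not on $T$. We set $\langle x\rangle=(1+|x|^2)^{1/2}$ and $y^\pm=\max(\pm y,0)$. Polar coordinates are $(r,\vt)$. For functions of a real variable $z$,
\[
(F\,|\,G)=\int_\R FG\,dz,\qquad \p_z^{-1}F=-\int_z^\infty F .
\]
We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We also fix a smooth partition of unity $\chi_j=\chi_0(\cdot-j)$, $j\in\mathbb Z^2$, with $\chi_j$ supported in the disc $B_j=\{|x-j|<2\}$.

The rest of this section reformulates the problem and collects elementary facts. Section 3 constructs the approximate solution. Section 4 solves the linearized system around it, and Section 5 proves the two theorems.

\subsection{Reformulation of \eqref{BFD}}
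Divide $x$ by $\sqrt\mu$ and $t$ by $\sqrt{\mu\gamma/(1-\gamma)}$. In the new variables, put $\zeta=-h/\epsilon$ and $\vv v=-\epsilon^{-1}\sqrt{\gamma(1-\gamma)}\,\na\phi$. It suffices to solve
\begin{equation}\label{sys}
\left\{\begin{aligned}
&(1-b\Delta)\p_th+\na\cdot(h\na\phi)+A\Delta\phi=0,\\
&(1-d\Delta)\p_t\phi+(1+c\Delta)h+\tfrac12|\na\phi|^2=0,
\end{aligned}\right.
\end{equation}
where, with $\beta=\sqrt{\mu_2/\mu}$,
\[
A=1+a\Delta-\gamma^{-1}|D|\coth(\beta|D|)+\gamma^{-2}|D|^2\coth^2(\beta|D|).
\]
System \eqref{abcd} corresponds to $A=1+a\Delta$, and we then set $\beta=1$. In both cases, the partial fraction expansions of $y\coth y$ and $y^2/\sinh^2y$ give constants $a_0,\dots,a_3$ such that
\begin{equation}\label{Ares}
A=a_0-\Delta\Big(a_1+\sum_{j\ge1}\big(a_2R_j+a_3M_jR_j^2\big)\Big),\qquad R_j=(M_j-\Delta)^{-1},\quad M_j=(\pi j/\beta)^2 .
\end{equation}
Moreover $A(\xi)\sim\langle\xi\rangle^{o_1}$ and $1-c|\xi|^2\sim\langle\xi\rangle^{o_2}$ with $o_1,o_2\in\{0,2\}$. We put
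\[
k_0=1+\tfrac12(o_1-o_2)\in\{0,1,2\},\qquad \cX^k=H^k\times H^{k+k_0}.
\]

For $V=(h,\phi)$, system \eqref{sys} reads $\p_tV=\Lambda V+Q(V,V)$. Here
\[
\Lambda(\xi)=\begin{pmatrix}0&P_1\\-P_2&0\end{pmatrix},\qquad P_1=\frac{|\xi|^2A(\xi)}{1+b|\xi|^2},\qquad P_2=\frac{1-c|\xi|^2}{1+d|\xi|^2},
\]
and $Q$ is the symmetric bilinear map given by $2Q((g,\psi),V)=\cK[\na\psi]V+\cK'[g]V$, with
\[
\cK[\vv u]V=-\big((1-b\Delta)^{-1}\na\cdot(h\vv u),\ (1-d\Delta)^{-1}(\vv u\cdot\na\phi)\big),\qquad
\cK'[g]V=-\big((1-b\Delta)^{-1}\na\cdot(g\na\phi),\ 0\big).
\]

\subsection{Technical lemmas}
Fix $\nu\in(0,1)$ with $8\nu\le\min(b^{-1/2},d^{-1/2},\pi/\beta)$. Let $|V|_{j,k}=\|\chi_jV\|_{\cX^k}$ and $[\vv u]_j=\|\vv u\|_{C^{k+3}(B_j)}$.

\begin{lemma}\label{local}
Let $k\ge3$ and $0\le t\le1$, and put $e_{ij}=e^{-4\nu|i-j|}$. Then
\begin{align*}
|e^{t\Lambda}V|_{i,k}&\lesssim\sum_je_{ij}|V|_{j,k},& |\Lambda V|_{i,k}&\lesssim\sum_je_{ij}|V|_{j,k+1},\\
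|\cK[\vv u]V|_{i,k+1}&\lesssim\sum_je_{ij}[\vv u]_j|V|_{j,k},& |\cK'[g]V|_{i,k}&\lesssim\sum_je_{ij}[g]_j|V|_{j,k},
\end{align*}
and $|Q(V,W)|_{i,k}\lesssim\sum_je_{ij}|V|_{j,k}\max_{|l-j|\le4}|W|_{l,k}$. For smooth $\vv u$, each component of $\cK[\vv u]$ obeys the same estimate from $H^s$ to $H^{s+1}$, for all $s\ge0$.
\end{lemma}

\begin{proof}
We have $P_1P_2\ge0$, and $\sqrt{P_1/P_2}\sim|\xi|^{k_0}$ for $|\xi|\ge1$. Hence $e^{t\Lambda}$ is bounded on $\cX^k$. All the symbols involved are holomorphic for $|\operatorname{Im}\xi|<8\nu$. For $|y|\le4\nu$, the multiplier $\Lambda(\xi+\mathrm iy)-\Lambda(\xi)$ is bounded on $\cX^k$, and so is $e^{t\Lambda(\xi+\mathrm iy)}$ by Duhamel's formula. Conjugating by $e^{y\cdot x}$, with $|y|=4\nu$ and $y$ parallel to $i-j$, produces the factor $e_{ij}$. The rest is the product rule in Sobolev spaces.
\end{proof}

The same product rule gives $\|Q(V,V)\|_{\cX^k}\lesssim\|V\|_{\cX^3}\|V\|_{\cX^k}$. So solutions in $C([0,T);\cX^3)$ are unique and keep any higher regularity of their data.

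We next introduce the solitary wave and its linearizations:
\[
U=3\operatorname{sech}^2\frac z{2\sqrt d},\qquad \Phi_0=\p_z^{-1}U,\qquad L_b=1-b\p_z^2-U,\qquad L=L_d,\qquad I=d\int U'^2 .
\]
We have $U-dU''=\frac12U^2$ and $dU'^2=U^2-\frac13U^3$. It follows that
\begin{equation}\label{ident}
\int U^2=5I,\qquad\int U^3=12I,\qquad\ker L=\R U',\qquad LU''=U'^2,\qquad L(U+zU')=\tfrac12U^2-2U .
\end{equation}
By the classical formula for the eigenvalues of a $\operatorname{sech}^2$ potential, $L_b$ has a kernel exactly when $y=2\sqrt{d/b}$ satisfies $(y+N)(y+N+1)=3y^2$ for some integer $N\ge0$. This means $d/b=\varrho_N$. Thus, when $d/b\notin\Sigma$, either $L_b$ is invertible or $b=d$.

Finally we solve \eqref{law}. Define analytic functions $\alpha(\vt)$, $q(\vt)>0$ and $f(\vt)$ by
\[
1+\alpha'=\frac{6(m+1)}{1+5\sin^2\alpha},\qquad\frac{q'}q=\frac{5(m+1)\sin\alpha\cos\alpha}{1+5\sin^2\alpha},\qquad\alpha(0)=0,\quad q(0)=1,\qquad f=\frac{q\cos\alpha}m .
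\]
Since $\alpha'\ge m$, the interval $J=\{|\alpha|\le\pi\}$ is contained in $[-\frac\pi2,\frac\pi2]$.

\begin{lemma}\label{harm}
Let $\tau_0=r^{-m}f(\vt)$, $S_0=|\na\tau_0|^{-1}$ and $\vv n_0=-S_0\na\tau_0$. Then $S_0=r^{m+1}/q$, and $(S_0,\vv n_0)$ satisfies \eqref{law}.
\end{lemma}

\begin{proof}
The equations give $f'=-q\sin\alpha$. Hence $S_0=r^{m+1}/q$ and $\vv n_0=\cos\alpha\,\vv e_r+\sin\alpha\,\vv e_\vt$. Both sides of \eqref{law} equal $6(m+1)\cos\alpha/\big(r(1+5\sin^2\alpha)\big)$.
\end{proof}

\section{An exponentially accurate approximate solution}

In this section we build a solution of \eqref{sys} as a formal series in $1/r$, with factorial bounds on its coefficients. We then truncate it near its least term.

\subsection{Spaces of formal series}
Let $w_n(z)=\sum_{i\le n}(\nu|z|)^i/i!$. Our profiles decay for $z>0$ and are asymptotic to a polynomial for $z<0$:
\[
F=1_{z<0}P+E,\qquad P=\sum_{i\le n}p_i\frac{(\nu z)^i}{i!},\qquad |F|_{[n]}=\sum_i|p_i|+\sup_z\frac{e^{2\nu|z|}|E(z)|}{w_n(z)} .
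\]
Given $K>0$ and $\kappa,\lam\in(0,1)$, we define for a formal series $F=\sum_{n\ge0}r^{-n}F_n(z,\vt)$
\[
\|F\|_\ell=\sum_{i\le\ell}\ \sum_{n,j\ge0}\frac{\lam^n\kappa^j}{(n+j)!}\,\sup_{\vt\in J}\,e^{-Kn|\vt|}\big|\p_z^i\p_\vt^jF_n\big|_{[n]} .
\]
Let $\cA_p^\ell$ be the Banach space of series with $\|F\|_\ell<\infty$ such that the polynomial part of $F_n$ has degree at most $(n-p)/2$. A negative degree means that this part vanishes.

A \emph{scalar series} has coefficients independent of $z$. Its norm $\|\cdot\|$ is defined in the same way, with absolute values in place of $|\cdot|_{[n]}$. The \emph{valuation} of a series is the first $n$ with $F_n\neq0$, and $F_0$ is its constant term. We write $\na_x$ for the gradient in $x$ at fixed $z$. In this subsection and the next, constants may depend on $K,\kappa,\ell$, but not on $\lam$.

\begin{lemma}\label{alg}
Let $\kappa$ be small.
\begin{itemize}
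\item[(i)] The scalar series form a Banach algebra acting on $\cA_p^\ell$. The product is bounded from $\cA_p^\ell\times\cA_{p'}^\ell$ to $\cA_{p+p'}^\ell$.
\item[(ii)] The operators $r^{-1}$ and $\na_x$ have norm $O(\lam)$ on scalar series and from $\cA_p^\ell$ to $\cA_{p+1}^\ell$. If $\sigma$ is a scalar series of valuation $\ge1$, then $\sigma$ and $\sigma z\p_z$ map $\cA_p^{\ell+1}$ to $\cA_{p+1}^\ell$ with norm $O(\|\sigma\|)$.
\item[(iii)] The maps $\p_z:\cA_p^{\ell+1}\to\cA_{p+2}^\ell$ and $\p_z^{-1}:\cA_2^\ell\to\cA_0^{\ell+1}$ are bounded.
\item[(iv)] For $M\ge16\nu^2$, the operator $(M-\p_z^2)^{-1}$ has norm $O(1/M)$ on $\cA_p^\ell$, and norm $O(1)$ from $\cA_p^\ell$ to $\cA_p^{\ell+2}$.
\item[(v)] If $L_b$ is invertible, then $L_b^{-1}:\cA_p^\ell\to\cA_p^{\ell+2}$ is bounded. The same holds for $L^{-1}$ between series orthogonal to $U'$.
\end{itemize}
\end{lemma}

\begin{proof}
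(i). We have $|P|\le w_n\sum|p_i|$ and $w_nw_{n'}\le\binom{n+n'}nw_{n+n'}$. Hence $|FG|_{[n+n']}\le\binom{n+n'}n|F|_{[n]}|G|_{[n']}$. Now use Leibniz' rule and $\binom{n+n'}n\binom{j+j'}j\le\binom{n+n'+j+j'}{n+j}$.

(ii). Write $\na_x=r^{-1}(\vv e_r\,r\p_r+\vv e_\vt\p_\vt)$. Raising $n$ by one gains the factor $\lam/(n+j+1)$. This pays for $r\p_r=-n$, and also for one $\vt$-derivative at the cost of $1/\kappa$. For the last claim, note that when $n\ge1$,
\[
\nu|zF|_{[n+n']}\le(n'+1)|F|_{[n']}\le\tbinom{n+n'}n|F|_{[n']} ,
\]
and argue as in (i).

(iii). For $z<0$ we have $\p_z^{-1}F=-\int_\R E+\int_0^zP+\int_{-\infty}^zE$. The tails of $E$ are estimated using $|w_n'|\le\nu w_n$.

(iv). The operator is convolution with $e^{-\sqrt M|z|}/(2\sqrt M)$, and the logarithm of $w_ne^{-2\nu|z|}$ is $2\nu$-Lipschitz. This handles $E$. The image of $1_{z<0}P$ is $1_{z<0}\sum_iM^{-1-i}P^{(2i)}$ plus a term $O(M^{-1}e^{-4\nu|z|}\sum|p_i|)$. One derivative is treated likewise, and the second one follows from the equation.

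(v). Let $G=(1-b\p_z^2)^{-1}$. Then $L_b^{-1}F=GF+L_b^{-1}(UGF)$, and $|UGF|\lesssim e^{-7\nu|z|}|F|_{[n]}$. On the fixed space $e^{-2\nu|z|}L^\infty$, the operator $1-GU$ is Fredholm, with the same kernel as $L_b$. This gives a bound independent of $n$. Derivatives are estimated from $L_b^{-1}F=G(F+UL_b^{-1}F)$. For $b=d$, note that $(UGF\,|\,U')=(F\,|\,U')$.
\end{proof}

We call $\cE=\sum_{i+j\le2}e_{ij}(\vt)(r\p_r)^i\p_\vt^j$ \emph{admissible} if its coefficients are analytic near $J$ and $e_{02}$ does not vanish on $J$. If $F$ is a scalar series of valuation $\ge1$, we let $\eta=\cE^{-1}F$ be the termwise solution of $\cE\eta=F$ with zero Cauchy data at $\vt=0$. Put $\|\eta\|_*=\|\eta\|+\|r\na\eta\|$.

\begin{lemma}\label{slow}
If $K$ is large and $\kappa$ is small, depending only on $\cE$, then
\[
\|\cE^{-1}F\|_*\lesssim\lam^{-1}\|r^{-1}F\|,\qquad\|\cE^{-1}F\|\lesssim\lam^{-2}\|r^{-2}F\| .
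\]
\end{lemma}

\begin{proof}
For $n\ge1$, the vector $Y=(n\eta_n,\eta_n')$ solves $Y'=n\mathsf M_nY+G$ and $Y(0)=0$, where $G=(0,F_n/e_{02})$. The matrices $\mathsf M_n$ are holomorphic and bounded by some $C_0$ on a fixed neighborhood of $J$. Take $K\ge C_0+1$, and set
\[
|Y|_{(p)}=\sum_j\frac{\kappa^j}{(n+j+p)!}\sup_Je^{-Kn|\vt|}|Y^{(j)}| .
\]
Gronwall's lemma gives $\sup e^{-Kn|\vt|}|Y|\le n^{-1}\sup e^{-Kn|\vt|}|G|$. So, for $p=1,2$, the term $j=0$ of $|Y|_{(p-1)}$ is at most $3|G|_{(p)}$. The other terms add up to
\[
\kappa|Y'|_{(p)}\le\kappa|G|_{(p)}+C\kappa n|Y|_{(p)}\le\kappa|G|_{(p)}+C\kappa|Y|_{(p-1)},
\]
with $C$ independent of $K$ and of small $\kappa$. We absorb the last term, working first with finite sums, and obtain $|Y|_{(p-1)}\lesssim|F_n|_{(p)}$. Multiply by $\lam^n$ and sum over $n$. The case $p=1$ gives the first estimate. The case $p=2$ gives the second one, since $|\eta_n|_{(0)}\lesssim|Y|_{(1)}$.
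\end{proof}

\subsection{The formal solution}
Let $\eta$ be a scalar series of valuation $\ge1$, with $\|\eta\|_*$ small. Set
\[
\tau_*=r^{-m}(f+\eta),\qquad S=|\na\tau_*|^{-1},\qquad\vv n=-S\na\tau_*,\qquad\vv\sigma=\na\log S .
\]
The series $\vv n$, $(r^{-m-1}S)^{\pm1}$ and $\log(r^{-m-1}S)$ are analytic functions of $(\eta,r\na\eta)$ in the scalar algebra. In particular $\|\vv\sigma\|\lesssim\lam$ and $\|S^{-1}\|\lesssim\lam^3$.

With $\tau=T-t$, we use the fast variable $z=S(\tau-\tau_*)$. It satisfies $\p_tz=-S$ and $\na z=\vv n+z\vv\sigma$. For $s=1,2$, we therefore have $\na(S^sF)=S^s\na_sF$ and $\Delta(S^sF)=S^s\Delta_sF$, where
\begin{gather*}
\na_s=\vv n\p_z+\cD_s,\qquad\cD_s=\na_x+\vv\sigma(z\p_z+s),\qquad\Delta_s=\p_z^2+\Delta_s'+\cD_s\cdot\cD_s,\\
\Delta_s'=\big(2\vv n\cdot\na_x+\na\cdot\vv n+\vv n\cdot\vv\sigma(2z\p_z+2s+1)\big)\p_z .
\end{gather*}
By Lemma \ref{alg}, $\cD_s$ has norm $O(\lam)$. For small $\lam$, a Neumann series then defines $(M_j-\Delta_1)^{-1}$ on $\cA_p^\ell$, with norm $O(1/M_j)$. Let $A_1:\cA_p^{\ell+2}\to\cA_p^\ell$ be given by \eqref{Ares} with $\Delta_1$ in place of $\Delta$. For $h=S\Theta$ and $\phi=S\Phi$, system \eqref{sys} becomes
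\begin{align}
(1-d\Delta_2)\p_z\Phi-\tfrac12|\na_1\Phi|^2&=S^{-1}(1+c\Delta_1)\Theta,\label{F1}\\
\mathcal H\Theta:=(1-b\Delta_2)\p_z\Theta-\na_2\cdot(\Theta\na_1\Phi)&=S^{-1}A_1\Delta_1\Phi .\label{F2}
\end{align}

\begin{proposition}\label{formal}
Let $d/b\notin\Sigma$ and $\ell=20$. There are $K,\kappa,\lam$ and a solution $(\eta,\Phi,\Theta)$ of \eqref{F1}-\eqref{F2} with $\|\eta\|_*\lesssim\lam$ and $\Phi,\Theta\in\cA_0^{\ell+2}$, such that $\eta$, $\Phi-\Phi_0$ and $\Theta$ have valuation $\ge1$.
\end{proposition}

\begin{proof}
The proof has four steps.

{\bf Step 1. Equation \eqref{F1} with a given right-hand side.} Replace the right-hand side by $G\in\cA_2^\ell$, of valuation $\ge2$, with $\|G\|_\ell\le\lam^2$. We look for $\Phi=\Phi_0+\p_z^{-1}\Psi$, where $\Psi\in\cA_2^{\ell+2}$ has valuation $\ge1$ and $(\Psi\,|\,U')=0$. The equation becomes $L\Psi=\cN_1+\cN_2+G$, with
\begin{align*}
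\cN_1&=d\Delta_2'U+\vv n\cdot\vv\sigma\,U(zU+\Phi_0),\\
\cN_2&=d\Delta_2'\Psi+d\cD_2\cdot\cD_2(U+\Psi)+\tfrac12\Psi^2+U\vv n\cdot\cD_1\p_z^{-1}\Psi+\Psi\,\vv n\cdot\cD_1\Phi+\tfrac12|\cD_1\Phi|^2 .
\end{align*}
Both terms lie in $\cA_2^\ell$, and $\cN_2$ has valuation $\ge2$. By \eqref{ident},
\[
d(\Delta_2'U\,|\,U')=I(\na\cdot\vv n+4\vv n\cdot\vv\sigma),\qquad(U(zU+\Phi_0)\,|\,U')=-\tfrac56\int U^3=-10I .
\]
Hence $(\cN_1\,|\,U')=-I(6\vv n\cdot\vv\sigma-\na\cdot\vv n)$, which is the origin of \eqref{law}. By Lemma \ref{harm},
\[
6\vv n\cdot\vv\sigma-\na\cdot\vv n=S^6\na\cdot(|\na\tau_*|^5\na\tau_*)=r^{-1}\cE_1\eta+\cN_3(\eta).
\]
Here $\cE_1$ is admissible, with $e_{02}=(1+5\sin^2\alpha)/q$. The remainder $\cN_3$ has valuation $\ge3$ and norm $O(\lam\|\eta\|_*^2)$. Let $\Pi'$ be the orthogonal projection on $(U')^\perp$. We have to solve
\begin{equation}\label{fix1}
\Psi=L^{-1}\Pi'(\cN_1+\cN_2+G),\qquad\eta=\cE_1^{-1}\Big(r\big(I^{-1}(\cN_2+G\,|\,U')-\cN_3\big)\Big).
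\end{equation}

Consider the set $\|\Psi\|_{\ell+2}\le C_1\lam$, $\|\eta\|_*\le C_2\lam$. For small $\lam$, we have on this set
\[
\|\cN_1\|_\ell\lesssim\lam,\qquad\|\cN_2\|_\ell\lesssim(1+C_1)^2\lam^2,\qquad\|\cN_3\|\le\lam^2 .
\]
The Lipschitz constant of $\cN_1$ in $\eta$, and that of $\cN_2$ in $\Psi$, are $O(\lam)$. Those of $\cN_2$ and $\cN_3$ in $\eta$ are $O(\lam^2)$. Choose $C_1$, then $C_2$, then $\lam$. By Lemmas \ref{alg} and \ref{slow}, the map in \eqref{fix1} preserves the set and is a contraction for the norm $\|\Psi\|_{\ell+2}+\lam^{1/2}\|\eta\|_*$. The same bounds show that its fixed point is Lipschitz in $G$, with constant $O(\lam^{-1})$ for the norm $\|\Psi\|_{\ell+2}+\|\eta\|_*$.

When $G=0$, the solution found for one value $\lam_0$ is also the solution for every $\lam<\lam_0$. Its terms of order $\ge n$ therefore have norm $O(\lam^n)$. Its first coefficients are computed recursively from \eqref{fix1}. They are analytic in $\vt$ and do not depend on $K,\kappa,\lam$. The coefficient $\Psi_1$ is the same for all $G$.

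{\bf Step 2. Equation \eqref{F2} for $b\ne d$.} From now on $\|G\|_\ell\le\lam^{7/2}$. We have $\mathcal H=\p_zL_b+\cW$, where $\cW:\cA_0^{\ell+2}\to\cA_2^{\ell-1}$ has norm $O(\lam)$, raises the valuation, and is Lipschitz in $(\eta,\Psi)$. We claim that $\mathcal H$ has a right inverse on the series of valuation $\ge3$, with values of valuation $\ge1$, such that
\begin{equation}\label{Hinv}
\|\mathcal H^{-1}\|\lesssim\lam^{-2},\qquad\mathcal H^{-1}\text{ is Lipschitz in }\cW\text{ with constant }O(\lam^{-4}).
\end{equation}
If $b\ne d$, then $L_b$ is invertible, and a Neumann series proves the claim.

{\bf Step 3. Equation \eqref{F2} for $b=d$.} Let $\Pi$ be the orthogonal projection on $U^\perp$, and let $\cG=L^{-1}\p_z^{-1}\Pi$. This is well defined because $(\p_z^{-1}F\,|\,U')=-(F\,|\,U)$. For a scalar series $y$, put
\[
\Theta=(1+\cG\cW)^{-1}(yU'+\cG F).
\]
Then $\mathcal H\Theta=F$ if and only if $(\cW\Theta\,|\,U)=(F\,|\,U)$. So we have to invert
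\[
\mathcal Py=\big(\cW(1+\cG\cW)^{-1}(yU')\,\big|\,U\big).
\]
By Step 1, $\cW=\cW_1+\cW_2+O(\lam^{5/2})$. Here $\cW_i$ is the part of $\cW$ which is homogeneous of degree $-i$ in $r$ when $G=0$. The remainder raises the valuation by at least $2$. Thus
\[
\mathcal Py=(\cW_1(yU')\,|\,U)+\big((\cW_2-\cW_1\cG\cW_1)(yU')\,\big|\,U\big)+O(\lam^{5/2}\|y\|).
\]

The first term vanishes. Indeed, with $\vv n$ and $\vv\sigma$ taken at $\eta=0$, and $\psi=r^{-1}\Psi_1$,
\[
\cW_1\Theta=-d\Delta_2'\p_z\Theta-\cD_2\cdot(\Theta U\vv n)-\p_z\big(\Theta(\psi+\vv n\cdot\vv\sigma(zU+\Phi_0))\big).
\]
The first two operators preserve parity in $z$, so they do not contribute. The last one contributes
\[
y\,(U'^2\,|\,\psi)+y\,\vv n\cdot\vv\sigma\,\Phi_0(0)\int U'^2 ,
\]
since $\Phi_0-\Phi_0(0)$ is odd. This sum is zero, because \eqref{ident}, the equation $L\psi=\cN_1$ and parity give
\[
(U'^2\,|\,\psi)=(U''\,|\,\cN_1)=\vv n\cdot\vv\sigma\,\Phi_0(0)\int UU''=-\vv n\cdot\vv\sigma\,\Phi_0(0)\int U'^2 .
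\]

The second term has the form $r^{-2}\cE_2y$. We compute its principal part. The $x$-derivatives in $\cW_1$ are $\mathsf T\,\vv n\cdot\na_x$, with $\mathsf T=-2d\p_z^2-U$. The second order $x$-derivatives in $\cW_2$ are $-d\Delta_x\p_z$. We have $\mathsf TU=-2U$ and $\mathsf TU'=\p_z(\frac12U^2-2U)$. Hence $\cG\mathsf TU'=U+zU'$ by \eqref{ident}. The principal part is therefore
\[
-d(U''\,|\,U)\Delta+2(U+zU'\,|\,U)(\vv n\cdot\na)^2=I\big(\Delta+5(\vv n\cdot\na)^2\big),
\]
and $\cE_2$ is admissible. It does not depend on $K,\kappa,\lam$, so we may fix $K$ and $\kappa$ from the start to suit both $\cE_1$ and $\cE_2$. The second estimate of Lemma \ref{slow} and a Neumann series give a right inverse of $\mathcal P$ of norm $O(\lam^{-2})$. The resulting formula for $\Theta$ yields \eqref{Hinv}.

{\bf Step 4. The coupled system.} The series $F=S^{-1}A_1\Delta_1\Phi$ belongs to $\cA_2^{\ell-1}$, has valuation $\ge3$, and has norm $O(\lam^3)$. Put $\Theta=\mathcal H^{-1}F$ and $\widetilde G=S^{-1}(1+c\Delta_1)\Theta$. Then $\|\Theta\|_{\ell+2}\lesssim\lam$. Moreover $\widetilde G\in\cA_2^\ell$ has valuation $\ge4$ and norm $O(\lam^4)$. By Step 1 and \eqref{Hinv}, the map $G\mapsto\widetilde G$ has Lipschitz constant
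\[
O(\lam^3\cdot\lam^{-4}\cdot\lam^3\cdot\lam^{-1})=O(\lam).
\]
For small $\lam$ it has a fixed point in the ball $\|G\|_\ell\le\lam^{7/2}$. The proposition follows.
\end{proof}

\subsection{Summation of the series}
The numbers $K,\kappa,\lam$ are now fixed. In the next statement, $S$ and $\tau_*$ denote actual functions, and $z=S(x)(\tau-\tau_*(x))$ with $\tau=T-t\in(0,1]$.

\begin{proposition}\label{approx}
There are $r_0,c_0>0$, smooth functions $S,\tau_*$ on $\Gamma=\{r\ge r_0,\ \vt\in J\}$, and a $C^{10}$ function $V_a=(h_a,\phi_a)$ of $(\tau,x)$ with the following properties, uniformly in $\tau$.
\begin{itemize}
\item[(a)] $S=r^{m+1}(q^{-1}+O(r^{-1}))$ and $\tau_*=r^{-m}(f+O(r^{-1}))$, and these expansions can be differentiated. Moreover $z\ge-r$ on $\Gamma$, and $z\ge r/(2m)$ where $|\alpha|\ge3\pi/4$.
\item[(b)] $V_a$ is supported in $\Gamma\cap\{z\le r/(2m)\}$. On $\Gamma$, the functions $h_a$ and $\na\phi_a-S\vv n_0U(z)$ are $O(r^me^{-\nu z^+})$, together with their $x$-derivatives of order $\le6$.
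\item[(c)] The error $F_a=\p_tV_a-\Lambda V_a-Q(V_a,V_a)$ satisfies $|F_a|_{j,3}\lesssim e^{-c_0|j|}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\|F\|_\ell\le1$ with $F\in\cA_0^\ell$, and let $1\le n\le r$. We have $w_ne^{-2\nu|z|}\le e^{-\nu|z|}$. For $-r\le z\le0$, we also have $n!\,r^{-n}|z|^i/i!\le(n/r)^{n-i}$, and only $i\le n/2$ occurs in the polynomial part. Hence, for $z\ge-r$ and $i,j,j'\le\ell$,
\[
\big|\p_z^i\p_\vt^j(r\p_r)^{j'}(r^{-n}F_n)\big|\le(C_3n/r)^{\lceil n/2\rceil}e^{-\nu z^+}.
\]
Choose $c_1\in(0,\frac12)$ with $2c_1C_3\le e^{-2}$, and define
\[
F^\sharp=\sum_n\chi\Big(\frac n{c_1r}\Big)r^{-n}F_n .
\]
The term of order $n\ge1$ in this sum is $O(r^{-1}ne^{-n}e^{-\nu z^+})$. Therefore
\begin{equation}\label{sharp}
F^\sharp=F_0+O(r^{-1}e^{-\nu z^+}),
\end{equation}
with derivatives. Furthermore, $\sharp$ commutes with products, with $\na_x$, and with multiplication by $r^{-1}$ or $z\vv\sigma$, up to errors $O(e^{-c_1r/2}e^{-\nu z^+/2})$. The reason is that the errors only contain terms of total order at least $c_1r-1$. The same statements hold for scalar series, without the factor in $z$.

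We now let $S$ and $\tau_*$ denote the functions $r^{m+1}(r^{-m-1}S)^\sharp$ and $r^{-m}(f+\eta^\sharp)$. Since $S\tau_*=(r/m)\cos\alpha+O(1)$, statement (a) holds for large $r_0$. Define
\[
\cS_sF=\big(1-\chi(r/r_0)\big)\,\chi(4mz/r)\,S^sF^\sharp(z,x),\qquad V_a=(\cS_1\Theta,\cS_1\Phi).
\]
By (a), these functions vanish near $\p\Gamma$, and we extend them by zero. Statement (b) follows by differentiating \eqref{sharp}, since $\na z=\vv n_0+O(\langle z\rangle/r)$.

Where the cut-off differs from $1$, either $r\le2r_0$ or $z\ge r/(4m)$. Hence, for a small $c_0\le\nu$, the following identities hold up to errors $O(e^{-c_0|x|})$, with the available derivatives:
\[
\p_t\cS_1F=-\cS_2\p_zF,\qquad\na\cS_sF=\cS_s\na_sF,\qquad\cS_1F\,\cS_1G=\cS_2(FG),\qquad\cS_1F=\cS_2(S^{-1}F).
\]
In particular, $(M_j-\Delta)\cS_1(M_j-\Delta_1)^{-1}F=\cS_1F+O(e^{-c_0|x|})$. Applying $R_j$, we get
\[
R_j\cS_1F=\cS_1(M_j-\Delta_1)^{-1}F+O(M_j^{-1}e^{-c_0|x|}).
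\]
Used twice, this gives the same error for $M_jR_j^2$. Since $\sum M_j^{-1}<\infty$, formula \eqref{Ares} yields $A\cS_1F=\cS_1A_1F+O(e^{-c_0|x|})$. By \eqref{F1}-\eqref{F2}, $V_a$ thus solves \eqref{sys} up to $O(e^{-c_0|x|})$ in $C^3$. Applying $(1-b\Delta)^{-1}$ and $(1-d\Delta)^{-1}$ proves (c).
\end{proof}

\section{The linearized system}

We construct a right inverse of
\[
\cL=\p_t-\Lambda-\cK[\na\phi_a]-\cK'[h_a]
\]
on exponentially decaying functions. No initial condition is imposed, and this freedom is essential.

\subsection{The case of a plane solitary wave}
We first consider
\begin{equation}\label{plane}
\p_tW=\cK[\vv u]W+F,\qquad\vv u=\vv nU(\vv n\cdot x-t),\qquad(t,x)\in\R\times\R^2,
\end{equation}
where $\vv n$ is a constant unit vector. The two components decouple. After a rotation, $\vv n=(1,0)$. We use the variables $(z,x)$, with $z=x_1-t$, and seek
\[
W=g(x)-\p_z^{-1}Z .
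\]
Thus $Z=\p_tW$, and $g$ is the wave lying ahead of the front.

Replace $\na_x$ by a complex frequency $\xi$ with $|\operatorname{Re}\xi|\le\nu/2$. With $\p_\xi=\p_z+\xi_1$, the two components of $\cK[\vv u]$ become
\[
\cK(\xi)=-\p_\xi(1-b\p_\xi^2-b\xi_2^2)^{-1}U\qquad\text{and}\qquad\cK(\xi)=-(1-d\p_\xi^2-d\xi_2^2)^{-1}U\p_\xi .
\]
Let $L^2_\nu=L^2(e^{2\nu|z|}dz)$. For each component, \eqref{plane} takes the form
\[
\mathcal M(\xi)(Z,g):=Z-\cK(\xi)(g-\p_z^{-1}Z)=F,\qquad\mathcal M(\xi):L^2_\nu\times\mathbb C\to L^2_\nu .
\]
The operators $U\p_z^{-1}$ and $U'\p_z^{-1}$ are compact on $L^2_\nu$, and $U\p_\xi=\p_\xi U-U'$. The remaining Fourier multipliers are uniformly bounded on $L^2_\nu$, and they tend strongly to zero as $|\xi|\to\infty$. Hence $\cK(\xi)\p_z^{-1}$ is compact, and its norm tends to zero as $|\xi|\to\infty$.

\begin{lemma}\label{onto}
There is a finite set $\Xi$ such that, for both components, $\mathcal M(\xi)$ is onto whenever $|\operatorname{Re}\xi|\le\nu/2$ and $\xi\notin\Xi$.
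\end{lemma}

\begin{proof}
The range is closed. Suppose that it is annihilated by some $Y\ne0$ with $e^{-\nu|z|}Y\in L^2$. Let $\cK^t$ be the transpose of $\cK(\xi)$. Varying $Z$ and $g$, we find
\[
Y(z)=\int_{-\infty}^z\cK^tY,\qquad\int_\R\cK^tY=0 .
\]
Because of the factor $U$, we have $e^{7\nu|z|}\cK^tY\in L^2$. So $Y$ decays exponentially at \emph{both} ends. This is where $g$ is used.

Let $b'=b$ for the first component and $b'=d$ for the second. Write $Y=e^{\xi_1z}(1-b'\xi_2^2-b'\p_z^2)w$, with $w=O(e^{-2\nu|z|})$. The equation $Y'=\cK^tY$ becomes
\begin{equation}\label{ode}
(\p_z+\xi_1)(1-b'\xi_2^2-b'\p_z^2)w=\begin{cases}Uw'&\text{for the first component,}\\(Uw)'&\text{for the second.}\end{cases}
\end{equation}
In the variable $y=\tanh(z/(2\sqrt d))$, we have $U=3(1-y^2)$ and $\p_z=(1-y^2)\p_y/(2\sqrt d)$. So \eqref{ode} is a Fuchsian equation whose only singular points are $\pm1$ and $\infty$.

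Its characteristic exponents as $z\to\pm\infty$ are $-\xi_1$ and $\pm\varkappa$, where $\varkappa^2=1/b'-\xi_2^2$ and $\operatorname{Re}\varkappa\ge7\nu$. The decay of $w$ selects, at each end, the Frobenius solution that behaves like $e^{-\varkappa|z|}$. Therefore
\[
w=(1-y^2)^{\varkappa\sqrt d}P(y),
\]
with $P$ holomorphic near $y=1$ and near $y=-1$. Then $P$ has no monodromy, so it is entire. It has polynomial growth because $\infty$ is a regular singular point. Hence $P$ is a polynomial, of some degree $N$.

Put $p=2\varkappa\sqrt d+N$, so that $\operatorname{Re}p>0$. Comparing the terms of order $y^{p+3}$ in \eqref{ode} as $y\to\infty$ gives
\[
(p+1)(p+2)=12d/b\quad\text{for the first component},\qquad p(p+1)=12\quad\text{for the second}.
\]
This leaves finitely many values of $N$ and $\varkappa$, hence of $\xi_2$. For each such choice, $w$ lies in a fixed finite dimensional space. Applying $(1-b'\xi_2^2-b'\p_z^2)^{-1}$ to \eqref{ode}, we see that $w$ is an eigenvector, with eigenvalue $\xi_1$, of an operator independent of $\xi_1$. Eigenvectors with distinct eigenvalues are linearly independent. So $\xi_1$ also takes finitely many values.
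\end{proof}

We fix $0<\delta\le\min(c_0,\nu/2)$ such that $\delta\ne|\operatorname{Re}\xi|$ for all $\xi\in\Xi$.

\begin{proposition}\label{planeprop}
For all unit vectors $\vv n,\vv e$, there is a linear solution operator $F\mapsto W$ for \eqref{plane} with the following property. If $|F(t)|_{i,4}\le e^{-4\nu|i|-3\nu|t|}$, then
\begin{equation}\label{Wbound}
\sup_{t\in\R}|W(t)|_{i,4}\lesssim\langle i\rangle^{-4}e^{-\delta\vv e\cdot i},
\end{equation}
uniformly in $\vv n$ and $\vv e$. If moreover $F=0$ for $t<t_1$, then $|W(t_1)|_{i,k}$ obeys the same bound for every $k$.
\end{proposition}

\begin{proof}
On the plane $\operatorname{Re}\xi=-\delta\vv e$, the operator $\mathcal M(\xi)$ is onto by Lemma \ref{onto}. For bounded $\xi$, we use the right inverse $\mathcal M^*(\mathcal M\mathcal M^*)^{-1}$. For large $\xi$, we take $g=0$ and $Z=(1+\cK(\xi)\p_z^{-1})^{-1}F$. A smooth cut-off in $\xi$ joins the two. The resulting right inverse is bounded together with its derivatives in $\operatorname{Im}\xi$, uniformly in $\vv e$ by compactness.

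Since $|z|\le|x|+|t|$, we have $\langle x\rangle^4e^{\delta\vv e\cdot x}F\in L^2(\R^2;L^2_\nu)$. By Plancherel's theorem, the same is true of $Z$. Also $\langle x\rangle^4e^{\delta\vv e\cdot x}g\in H^k$ for all $k$, because $g$ only has bounded frequencies. We take real parts. Integrating $Z$ in $z$ gives \eqref{Wbound} with the norm of $L^2(B_i)$ on the left.

Next, use the identity $W=g+\int_{-\infty}^t(F+\cK[\vv u]W)\,dt'$. The integral $\int_\R[\vv u]_j\,dt$ is bounded uniformly in $j$. By Lemma \ref{local}, each use of the identity gains one derivative and preserves the weight, as long as $F$ is regular enough. This proves both claims.
\end{proof}

\subsection{The case of the curved front}
From now on $k=3$ and $|V|_j=|V|_{j,3}$. Define $\bar z=\min(z,r/(2m))$ on $\Gamma$, and $\bar z=r/(2m)$ elsewhere in $\{r\ge r_0\}$. Extend $\bar z$ to $r\le r_0$ by homogeneity of degree one. By Proposition \ref{approx}(a), $|\bar z|\le|x|$, the function $\bar z$ is nonincreasing in $t$, and it is Lipschitz in $x$ with a uniform constant $C_*\ge1$. With $\delta'=\delta/(2C_*)$, set
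\[
\omega_j(t)=e^{\delta|j|-\delta'\bar z(t,j)^-},\qquad\fm_j(t)=\langle j\rangle^{m+1}e^{-\delta'\bar z(t,j)^+}.
\]
These weights satisfy
\begin{equation}\label{weights}
e^{\delta|j|/2}\le\omega_j\le e^{\delta|j|},\qquad\frac{\omega_i}{\omega_j}+\frac{\fm_i}{\fm_j}\lesssim e^{\nu|i-j|},\qquad\omega_j(t)\int_0^t\frac{\fm_j+T^{-1}}{\omega_j}\,dt'\lesssim1 .
\end{equation}
For the last bound, use $\p_tz=-S\sim-\langle j\rangle^{m+1}$ where $\bar z=z$, and note that $\fm_j\lesssim1$ elsewhere.

Let $\mathbb V$ and $\mathbb F$ be the subspaces of $C([0,T);\cX^3)$ defined by the norms
\[
\|V\|_{\mathbb V}=\sup_{j,t}\omega_j|V(t)|_j,\qquad\|F\|_{\mathbb F}=\sup_{j,t}\frac{\omega_j|F(t)|_j}{\fm_j+T^{-1}} .
\]

\begin{proposition}\label{right}
For small $T$, there is a linear map $\mathcal R:\mathbb F\to\mathbb V$ with $\cL\mathcal RF=F$ and $\|\mathcal R\|\lesssim1$. Moreover $|\mathcal RF(0)|_{j,k}\le C_ke^{-\delta|j|}\|F\|_{\mathbb F}$ for every $k$.
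\end{proposition}

\begin{proof}
Let $\|F\|_{\mathbb F}=1$. We construct $V$, linear in $F$ and obeying the stated bounds, such that $\|\cL V-F\|_{\mathbb F}\le\frac12$. A Neumann series then concludes. We shall choose a large $\rho$, then a much larger $R$, and then $T$. Implicit constants do not depend on these three numbers.

{\bf Step 1. Freezing the front.} Let $\mathcal J$ be the set of lattice points $j\in\Gamma$ with $|j|\ge R$ and $|\alpha|\le7\pi/8$. For $j\in\mathcal J$, put
\begin{gather*}
S_j=S(j),\qquad\vv n_j=\vv n_0(j),\qquad\vv e_j=j/|j|,\qquad z_j=z(t,j),\\
y_j(t,x)=z_j+\vv n_j\cdot(x-j),\qquad\vv u_j=S_j\vv n_jU(y_j).
\end{gather*}
For $|x-j|\le4\rho$, Proposition \ref{approx}(a) shows that $z-y_j$ and its $x$-derivatives are bounded by $C_\rho\langle z_j\rangle/R$. Together with (b), this gives
\begin{align}
[\na\phi_a-\vv u_j]_l&\le C_\rho R^{-1}\fm_l&&\text{for }j\in\mathcal J,\ |l-j|\le3\rho,\label{E1}\\
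[\na\phi_a]_j&\lesssim R^{m+1}&&\text{for }j\notin\mathcal J,\label{E2}\\
[h_a]_j&\lesssim R^{-1}\fm_j+R^m&&\text{for all }j.\label{E3}
\end{align}
If $R$ is large in terms of $\rho$, then for $|l-j|\le3\rho$ we also have $|z(t,l)|\le2|y_j(t,l)|+1$ and $\vv e_j\cdot l\ge|l|-1$. Hence
\begin{equation}\label{E4}
\pi_j(l):=S_je^{-2\delta'|y_j(t,l)|-\delta\vv e_j\cdot l}\lesssim\fm_l/\omega_l\qquad\text{for }|l-j|\le3\rho .
\end{equation}

{\bf Step 2. Definition of $V$.} Let $V_1=\int_0^te^{(t-t')\Lambda}F\,dt'$. By Lemma \ref{local} and \eqref{weights}, $\|V_1\|_{\mathbb V}\lesssim1$. For $j\in\mathcal J$, let $F_j=\cK[\vv u_j](\chi_jV_1)$, extended by zero outside $[0,T)$. Then
\[
|F_j|_{i,4}\lesssim S_je^{-\delta|j|}e^{-4\nu|i-j|-3\nu|z_j|}.
\]
Apply Proposition \ref{planeprop} in the variables $x-j$ and $-z_j$, with the vectors $\vv n_j,\vv e_j$. Since $\p_tz_j=-S_j$, we obtain a solution of $\p_tW_j=\cK[\vv u_j]W_j+F_j$ with
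\begin{equation}\label{Wj}
|W_j|_{l,4}\lesssim\langle l-j\rangle^{-4}e^{-\delta\vv e_j\cdot l}.
\end{equation}
Put $\psi_j=\chi(|x-j|/\rho)$, and
\[
V_2=\sum_{j\in\mathcal J}\psi_jW_j,\qquad V=V_1+V_2 .
\]
Then $|V_2|_{i,4}\lesssim e^{-\delta|i|}$, so $\|V\|_{\mathbb V}\lesssim1$. The bound on $V(0)=V_2(0)$ in every $\cX^k$ follows from the last part of Proposition \ref{planeprop}.

{\bf Step 3. Estimate on the error.} We have
\begin{align*}
\cL V-F={}&-\cK'[h_a]V-\Lambda V_2-\sum_{j\notin\mathcal J}\cK[\na\phi_a](\chi_jV_1)-\sum_{j\in\mathcal J}\cK[\na\phi_a-\vv u_j](\chi_jV_1+\psi_jW_j)\\
&+\sum_{j\in\mathcal J}\Big(\psi_j\cK[\vv u_j]\big((1-\psi_j)W_j\big)-(1-\psi_j)\cK[\vv u_j](\psi_jW_j+\chi_jV_1)\Big).
\end{align*}
By Lemma \ref{local}, \eqref{weights} and \eqref{E1}-\eqref{E3}, the first line has $\mathbb F$-norm at most $C_\rho R^{-1}+CTR^{m+1}$.

By \eqref{Wj}, the norm $|\cdot|_i$ of the second line is bounded by a constant times
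\[
\sum_{j,l}e^{-4\nu|i-l|}\langle l-j\rangle^{-4}\pi_j(l).
\]
This sum only involves pairs such that one of the points $i,l$ lies within $3\rho$ of $j$, and the other one lies at distance at least $\rho/2$ from $j$. We have $\pi_j(l)\le e^{\nu|i-l|}\pi_j(i)$. So in both cases, \eqref{E4} and \eqref{weights} give $\pi_j(l)\lesssim e^{2\nu|i-l|}\fm_i/\omega_i$. The second line therefore has $\mathbb F$-norm at most
\[
C\sup_i\sum_{|i-l|+|l-j|\ge\rho/2}e^{-2\nu|i-l|}\langle l-j\rangle^{-4}\lesssim\rho^{-1}.
\]
Altogether,
\[
\|\cL V-F\|_{\mathbb F}\le C\rho^{-1}+C_\rho R^{-1}+CTR^{m+1}.
\]
Choosing $\rho$, $R$ and $T$ in this order makes the right-hand side at most $\frac12$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Both theorems reduce to \eqref{sys}.

{\bf Step 1. The exact solution.} Since $\delta\le c_0$, Proposition \ref{approx}(c) gives $\|F_a\|_{\mathbb F}\lesssim T$. Since $\omega_j\ge1$, Lemma \ref{local} gives
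\[
\|Q(V,W)\|_{\mathbb F}\lesssim T\|V\|_{\mathbb V}\|W\|_{\mathbb V}.
\]
At $t=0$, the function $V_a$ has compact support. By mollification, we choose a compactly supported $V_c$, independent of $t$, such that $V_a|_{t=0}+V_c\in C^\infty$. We take it so small in $\cX^4$ that $\|V_c\|_{\mathbb V}+\|\cL V_c\|_{\mathbb F}\le T$.

For small $T$, Proposition \ref{right} shows that
\[
V\longmapsto V_c+\mathcal R\big(Q(V,V)-F_a-\cL V_c\big)
\]
is a contraction of the unit ball of $\mathbb V$. Its fixed point satisfies $\cL V=Q(V,V)-F_a$. Hence $(h,\phi)=V_a+V$ solves \eqref{sys} in $C([0,T);\cX^3)$.

By the last part of Proposition \ref{right}, the initial value of this solution is smooth and decays exponentially with all its derivatives. The solution therefore belongs to $C([0,T);\cX^k)$ for all $k$.

{\bf Step 2. The blow-up.} The correction $V$ is bounded in $\cX^3$, uniformly on $[0,T)$. So $h-h_a$ and $\na\phi-\na\phi_a$ are bounded in $L^\infty$.

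On the support of $V_a$ we have $z\le r/(2m)$, which implies $r\lesssim\tau^{-1/m}$. Proposition \ref{approx}(b) then gives $\|\na\phi\|_{L^\infty}\lesssim\tau^{-1-1/m}$. It also shows that $h$ and $\na\phi$ are uniformly bounded on bounded sets.

On the ray $\vt=0$ we have $f=1/m$. For small $\tau$, this ray contains a point where $z=0$ and $r\sim\tau^{-1/m}$. On the unit disc around that point, Proposition \ref{approx}(b) gives
\[
|\na\phi|\sim r^{m+1}\sim\tau^{-1-1/m}.
\]
This proves \eqref{rate} and completes the proof of both theorems.\qed

\section{Final comments}

Theorem \ref{T1} answers the large data question of \cite{SX} in the plane for $b,d>0$ and $d/b\notin\Sigma$. It does not settle the whole question. The one-dimensional systems are not covered, since a front on the line has no curvature to accelerate it. The cases $b=0$ and $d=0$ are not covered either, since we used that $\cK$ gains a derivative. The condition $d/b\notin\Sigma$ enters only in the solution of \eqref{F2}, and we expect that it can be removed.

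The data that we construct are finely tuned at infinity. It remains open whether blow-up occurs for compactly supported data, for an open set of data, or for data satisfying the non-cavitation condition.

\end{document}
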